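\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\haf}{\operatorname{haf}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cyc}{\operatorname{cyc}}

\title{Random Determinants and Perfect Matchings without Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The determinant of a skew-symmetric Gaussian matrix is an unbiased estimator of the number of perfect matchings of a graph. Its error is known to be subexponential for dense graphs with strong expansion. We show that regular graphs of large degree need neither density nor expansion. It suffices that every odd vertex set of a simple $d$-regular graph is left by at least $d$ edges. Our approach studies the log-determinant through a sequential process of likelihood ratios, whose increments are logarithms of normalized quadratic forms. The analysis requires the exponential order of the mean. To find it, we prove an asymptotic van der Waerden theorem for hafnians: every such graph on $n$ vertices has $((1+o(1))d/e)^{n/2}$ perfect matchings as $d\to\infty$, uniformly in $n$. For simple graphs, this gives the optimal growth constant in the large-degree conjecture of Lov\'asz and Plummer.
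\end{abstract}

\section{Introduction}

Counting perfect matchings by random determinants goes back to Godsil and Gutman (1981). One places independent centered weights on the edges of a graph, arranges them in a skew-symmetric matrix, and computes the determinant. If the weights have unit variance, its mean is the number of perfect matchings. Barvinok (1999) showed that for Gaussian weights on a graph with $n$ vertices the relative error is at most $C^n$ with high probability. For bipartite graphs, where the target is a permanent, subexponential errors were established under positivity or connectivity assumptions (see Friedland, Rider and Zeitouni, 2004; Costello and Vu, 2009; Rudelson and Zeitouni, 2016, among others).

Much less is known for general graphs, where the target is a hafnian. The closest work is that of Rudelson, Samorodnitsky and Zeitouni (2016). They prove a subexponential error for dense graphs with a strong vertex expansion property, and they show by an example that the estimator can fail under weaker expansion. The new difficulty is parity. A disjoint union of odd cliques is regular, yet its determinant vanishes identically. Recently, Han and Song (2026) obtained circular and elliptic laws for doubly stochastic variance profiles by comparing log-determinants with their second moments. As the same example shows, a limiting spectral law does not determine the determinant at the origin.

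For regular graphs even the exponential order of the mean has been unknown. A simple $d$-regular graph has at most $(d!)^{n/(2d)}=((1+o(1))d/e)^{n/2}$ perfect matchings (Kahn and Lov\'asz; see Alon and Friedland, 2008). For bipartite graphs, the van der Waerden inequality gives a matching lower bound. Lov\'asz and Plummer (1986) conjectured that also in the non-bipartite case the number is exponential in $n$, with a base that diverges with $d$. Following Esperet et al.\ (2011), the conjecture is stated for $(d-1)$-edge-connected graphs. Table~\ref{tab} collects the available bounds, and we also refer to Ebrahimnejad, Nagda and Oveis Gharan (2022) for strong spectral expanders. The fourth row comes from a recent preprint on the entropy of perfect matchings. We quote it from memory and do not use it.

\begin{table}[h]
\centering
\begin{tabular}{lll}
Class of $d$-regular graphs & Lower bound & Reference\\ \hline
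bipartite & $(d/e)^{n/2}$ & Egorychev (1981), Falikman (1981)\\
simple, $d\ge n/2$ & $((1-o(1))d/e)^{n/2}$ & Cuckler and Kahn (2009)\\
$(d-1)$-edge-connected & $2^{cn}$ & Esperet et al.\ (2011)\\
odd cuts of size $\ge d$ & $(d/e^2)^{n/2}$ & OpenAI (2026)\\
simple, odd cuts of size $\ge d$ & $((1-o(1))d/e)^{n/2}$ & Corollary~\ref{cor}\\ \hline
\end{tabular}
\caption{\it Lower bounds on the number of perfect matchings ($n$ even).}
\label{tab}
\end{table}

Our starting point is the change point analysis of D\"ornemann and Dette (2024). They treat log-determinants of nested subsamples as a sequential process of likelihood ratios. Following Girko's method of perpendiculars, they decompose it into logarithms of normalized quadratic forms, each in one fresh vector, and apply martingale arguments. Their projections have a deterministic trace because the data can be whitened, which is impossible for a general graph. We therefore replace projections by conditional expectations. The increments remain normalized quadratic forms, and they can be controlled without any estimate on small eigenvalues. The main contributions are the following.

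\begin{itemize}
\item We prove that the Gaussian estimator has a subexponential error for every simple $d$-regular graph with odd cuts of size at least $d$, however slowly $d$ diverges. The result extends to weighted graphs.
\item We determine the exponential order of the number of perfect matchings of these graphs. The proof shows, by linear programming duality, that most near-perfect matchings can be made perfect by changing $o(n)$ edges.
\item Along the way, we obtain a general principle for Gaussian polynomials that are affine in each of $n$ blocks of variables. If the kurtosis is $e^{o(n)}$, then the typical size equals the $L^2$-norm up to a factor $e^{o(n)}$.
\end{itemize}

Section~\ref{sec2} states the results, Section~\ref{sec3} discusses the assumptions, and Section~\ref{sec4} lists open questions. The proofs are given in Section~\ref{sec5}, with auxiliary results in Appendix~\ref{app}.

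\section{Hafnian estimation by a sequential likelihood ratio process}\label{sec2}

Let $V=\{1,\dots,n\}$ and let $S=(s_{uv})$ be a symmetric nonnegative $n\times n$ matrix with zero diagonal. Let $G=(V,E)$ be the graph of its positive entries. For $F\subset E$ put
\[
s(F)=\sum_{e\in F}s_e,\qquad w(F)=\prod_{e\in F}s_e .
\]
For $U\subset V$, let $\partial U$ be the set of edges with exactly one endpoint in $U$, and put $\kappa(U)=s(\partial U)$. The hafnian is $\haf S=\sum_M w(M)$, where the sum runs over the perfect matchings of $G$. We work under the following assumptions.

\begin{enumerate}[label=(A-\arabic*)]
\item\label{A1} $\kappa(\{v\})=1$ for all $v\in V$.
\item\label{A2} $\kappa(U)\ge1$ for all $U\subset V$ of odd cardinality.
\item\label{A3} There are real numbers $d\ge2$ and $a\ge1$ such that $d^{-a}\le s_e\le d^{-1}$ for all $e\in E$.
\end{enumerate}

By Edmonds (1965), \ref{A1} and \ref{A2} say precisely that $(s_e)$ is a convex combination of perfect matchings. In particular $n$ is even. Moreover, $n>d$, and all degrees of $G$ are at most $d^a$. Throughout, $C$ denotes a constant that depends only on $a$ and may change from line to line.

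Let $(g_{uv})_{u<v}$ be independent standard normal variables, and let $W$ be the skew-symmetric matrix with $W_{uv}=\sqrt{s_{uv}}\,g_{uv}$ for $u<v$. Expanding the Pfaffian in $\det W=(\Pf W)^2$ gives $\E\det W=\haf S$.

To analyze $\det W$, consider independent standard Gaussian vectors $\xi_1,\dots,\xi_n$ of arbitrary dimensions. Let $P(\xi_1,\dots,\xi_n)$ be a nonzero real polynomial that is affine in each $\xi_i$, and define
\begin{equation}\label{LR}
f=\frac{P^2}{\E P^2},\qquad \Lambda_I=\E[f\mid \xi_i,\ i\in I],\quad I\subset\{1,\dots,n\}.
\end{equation}
Then $\Lambda_I$ is the likelihood ratio, based on the subsample $I$, of the biased law $f\,d\PR$ against $\PR$. Along a nested sequence of subsamples it is a martingale that runs from $1$ to $f$. Our first result controls its terminal value.

\begin{proposition}\label{prop1}
There are absolute constants $\gamma\in(0,1)$ and $C'$ with the following property. If $\E f^2\le e^{\delta n}$ for some $\delta>0$, then
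\[
0\le-\E\log f\le C'(\delta^\gamma n+1)\qquad\text{and}\qquad \Var(\log f)\le C'n .
\]
\end{proposition}

\begin{remark}
The Paley--Zygmund inequality only shows that $f\ge1/2$ with probability at least $e^{-\delta n}/4$. Proposition~\ref{prop1} gives a lower bound that holds with high probability. Its proof is an entropy bootstrap in the spirit of Johansson, Kahn and Vu (2008). The case $\delta\ge 1$ is essentially the argument of Barvinok (1999).
\end{remark}

Applying the proposition to $P=\Pf W$ leads to the main result.

\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ such that under \ref{A1}--\ref{A3}
\[
\E\Big|\log\det W+\frac n2\Big|\le Cnd^{-c},\qquad
\PR\Big(\big|\log\det W-\log\haf S\big|>Cnd^{-c}\Big)\le Cn^{-1/2}.
\]
\end{theorem}

To verify the moment condition in Proposition~\ref{prop1}, we need a sharp lower bound on $\E\det W$. It is provided by the next theorem.

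\begin{theorem}\label{thm2}
Under \ref{A1}--\ref{A3},
\[
-Cn\,\frac{\log d}{d^{1/12}}\ \le\ \log\haf S+\frac n2\ \le\ Cn\,\frac{\log d}{d}.
\]
\end{theorem}

The upper bound is classical, and the lower bound is the new part. Taking for $S$ the adjacency matrix of a regular graph divided by its degree, we obtain the following consequence.

\begin{corollary}\label{cor}
Let $G$ be a simple $d$-regular graph on $n$ vertices, $d\ge2$, such that $|\partial U|\ge d$ for every odd set $U$. Then the number of perfect matchings of $G$ equals
\[
(d/e)^{n/2}\exp\big(O(nd^{-1/12}\log d)\big).
\]
With probability $1-O(n^{-1/2})$, the Gaussian estimator approximates this number within a factor $\exp(O(nd^{-c}))$. All constants are absolute.
\end{corollary}

\section{Scope of the results}\label{sec3}

\noindent\textbf{Graphs that are covered.} For an odd set $U$ in a $d$-regular graph we have $|\partial U|\equiv d\pmod 2$. Hence Corollary~\ref{cor} applies to all simple $(d-1)$-edge-connected $d$-regular graphs of even order. It also applies to all simple $d$-regular graphs with a proper $d$-edge-coloring, because each color class meets $\partial U$.

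Multiplying $s_{uv}$ by $\lambda_u\lambda_v$ multiplies $\haf S$ and $\det W$ by the same factor. So the error bound for the estimator holds for every matrix that can be scaled to satisfy \ref{A1}--\ref{A3}. We do not claim that this covers all irregular graphs admitted by Rudelson, Samorodnitsky and Zeitouni (2016).

\medskip
\noindent\textbf{The role of \ref{A2}.} In Corollary~\ref{cor}, the cut condition cannot be replaced by the existence of a perfect matching. Let $d\ge3$ be odd, and take disjoint sets $A_1,B_1,\dots,A_r,B_r$ of size $d$. Join $A_i$ to $B_i$ by a complete bipartite graph minus a perfect matching, and join $B_i$ to $A_{i+1}$ by a perfect matching. Now remove from $K_{d+2}$ a path on three vertices and a perfect matching of the other vertices, so that exactly one vertex has degree $d-1$. Attach a copy of this graph, by a bridge at that vertex, to each vertex of $A_1\cup B_r$.

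The resulting graph is simple, connected and $d$-regular, and it has perfect matchings. Each of them contains all bridges, and then all edges from $B_i$ to $A_{i+1}$. Their number therefore does not grow with $r$.

\section{Future directions}\label{sec4}

We have not optimized the exponents $1/12$ and $c$. Disjoint copies of $K_{d,d}$ show that the upper bound in Theorem~\ref{thm2} has the right order, and it would be interesting to know whether the lower bound holds with an error of that order. Our proof also leaves open whether the lower bound on the entries in \ref{A3} can be dropped. Finally, it does not cover the estimator with random signs, since Lemma~\ref{lemQ} below fails for discrete variables.

\section{Proofs of main results}\label{sec5}

We write $\eta=d^{-1/2}$ and note that $n\eta\ge1$. For a permutation $\pi$ of $V$, let $w(\pi)=\prod_v s_{v\pi(v)}$, and let $\cyc(\pi)$ be its number of cycles.

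\subsection{Proof of Theorem~\ref{thm1}}

We use two lemmas, whose proofs can be found in Appendix~\ref{app}.

\begin{lemma}\label{lemC}
$\sum_\pi w(\pi)\,3^{\cyc(\pi)}\le\exp(-n+Cn\eta)$.
\end{lemma}

\begin{lemma}\label{lemQ}
There is an absolute constant $C_0\ge1$ with the following property. If $Q\ge0$ is a polynomial of degree at most two in a standard Gaussian vector and $\E Q=1$, then
\[
\E(\log Q)^2\le C_0,\qquad -\E\log Q\le C_0\min\{1,\E[Q\log Q]\}.
\]
\end{lemma}

Given Proposition~\ref{prop1} and Theorem~\ref{thm2}, the main result follows quickly.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Put $\xi_u=(g_{uv})_{v>u}$. A perfect matching has exactly one edge at $u$, so $P=\Pf W$ is affine in each $\xi_u$. With this choice, $f=\det W/\haf S$.

Expand $P^4$ as a sum over quadruples of perfect matchings. A quadruple has nonzero expectation only if every edge occurs an even number of times. Its union then consists of disjoint fourfold edges and even cycles of double edges. A fourfold edge $e$ contributes $3s_e^2$. Along a cycle, one pair of matchings alternates with the complementary pair. This leaves six assignments, that is, three for each orientation of the cycle. Ignoring signs and using Lemma~\ref{lemC}, we get
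\[
\E P^4\le\sum_\pi w(\pi)3^{\cyc(\pi)}\le\exp(-n+Cn\eta).
\]
By Theorem~\ref{thm2}, it follows that $\E f^2\le e^{\delta n}$ with $\delta=Cd^{-1/13}$.

Set $c=\gamma/13$. Proposition~\ref{prop1} gives $|\E\log f|\le Cnd^{-c}$. Since $\log^+f\le f$, we have $\E|\log f|\le2-\E\log f$. Together with Theorem~\ref{thm2}, this proves the first assertion. The second follows from Chebyshev's inequality and $d<n$, since
\[
\PR\big(|\log f-\E\log f|>nd^{-c}\big)\le C'd^{2c}/n\le C'n^{-1/2}.\qedhere
\]
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop1} -- the sequential process}

Each $\Lambda_I$ in \eqref{LR} is a nonnegative polynomial with mean one, so it is positive almost surely. Put $R(I)=-\E\log\Lambda_I$, which is nonnegative by Jensen's inequality. For $i\notin I$, let $Q_{I,i}=\Lambda_{I\cup\{i\}}/\Lambda_I$. Conditionally on $(\xi_j)_{j\in I}$, this is a nonnegative quadratic polynomial in $\xi_i$ with mean one. By Lemma~\ref{lemQ},
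\begin{equation}\label{inc}
R(I\cup\{i\})-R(I)\le C_0\min\{1,\E[Q_{I,i}\log Q_{I,i}]\}.
\end{equation}
In particular, all $R(I)$ are finite.

\medskip
\noindent\textbf{Step 1: a law with a change point.} Let $F=f/\Lambda_I$ and $d\nu=F\,d\PR$. Under $\nu$, the blocks in $I$ have their original law, and the remaining blocks follow the conditional biased law. Put $H(I)=\E[F\log F]$. This is finite, because conditionally on the blocks in $I$ the function $F$ is a polynomial of degree at most $2n$ with mean one, and moments of Gaussian polynomials of bounded degree are comparable.

Conditionally on the blocks in $I$, the function $F$ is a probability density with respect to a product measure, and its marginal densities are the $Q_{I,i}$. Superadditivity of relative entropy gives
\begin{equation}\label{super}
\sum_{i\notin I}\E[Q_{I,i}\log Q_{I,i}]\le H(I).
\end{equation}
Next, $\E_\nu\log\Lambda_I=-R(I)$, so that $\E_\nu\log f=H(I)-R(I)$. Jensen's inequality yields
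\[
2\big(H(I)-R(I)\big)-H(I)=\E_\nu\log\frac{f^2}{F}\le\log\E f^2\le\delta n .
\]
Hence
\begin{equation}\label{ent}
H(I)\le\delta n+2R(I).
\end{equation}

\noindent\textbf{Step 2: choice of the subsamples.} Start from $I_0=\emptyset$. Obtain $I_{j+1}$ from $I_j$ by adding an index that minimizes $R$, and put $z_j=\delta n+2R(I_j)$. By \eqref{inc}, \eqref{super} and \eqref{ent},
\[
z_{j+1}\le z_j\Big(1+\frac{2C_0}{n-j}\Big),\qquad\text{and therefore}\qquad z_{n-k}\le\delta n\,(n/k)^{2C_0}\quad(1\le k\le n).
\]
Let $\gamma=1/(2C_0+1)$. If $\delta<1$, choose $k=\lceil\delta^\gamma n\rceil$, so that $z_{n-k}\le\delta^\gamma n$. By \eqref{inc}, each of the last $k$ steps increases $R$ by at most $C_0$. Thus
\[
-\E\log f=R(I_n)\le\delta^\gamma n/2+C_0(\delta^\gamma n+1).
\]
If $\delta\ge1$, then \eqref{inc} alone gives $R(I_n)\le C_0n$, which suffices.

\medskip
\noindent\textbf{Step 3: the variance.} Conditionally on all blocks except $\xi_i$, the variance of $\log f$ is at most $C_0$ by Lemma~\ref{lemQ}. The Efron--Stein inequality gives $\Var(\log f)\le C_0n$. \qed

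\subsection{Proof of Theorem~\ref{thm2}}

We need the following weighted form of Bregman's inequality, proved in Appendix~\ref{app}. Bounds of this type are due to Soules (2003).

\begin{lemma}\label{lemB}
Let $B$ be a nonnegative $k\times k$ matrix with entries at most $3/d$, whose $i$th row sum is at most $r_i\in[1/3,3]$. Then $\per B\le e^{Ck(\log d)/d}\prod_{i=1}^k(r_i/e)$. If $B$ is symmetric with zero diagonal, then also $(\haf B)^2\le\per B$.
\end{lemma}

This gives the upper bound in Theorem~\ref{thm2}. By Edmonds' theorem $G$ has a perfect matching, so $\haf S\ge d^{-an/2}$. This gives the lower bound when $d$ is bounded. From now on we assume that $d$ is sufficiently large in terms of $a$, and we put
\[
b=d^{1/6},\qquad L=\lceil d^{1/12}\rceil,\qquad N=\lceil d^a\rceil .
\]
For $\ell:E\to\R$, write $\langle s,\ell\rangle=\sum_{e\in E}s_e\ell_e$ and $\ell(M)=\sum_{e\in M}\ell_e$. Let $[x]_\alpha^\beta=\min\{\beta,\max\{\alpha,x\}\}$.

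We first introduce a class of test functions. For a labeling $\omega:V\to\{1,\dots,N\}$ set
\[
T(u)=\{v:\omega(v)\le Nbs_{uv}\},\qquad T=\{v:\omega(v)\le Nb/d\}.
\]
Thus $T(u)$ is a subset of $T$ and consists of neighbors of $u$. Call $\omega$ \emph{sparse} if $|T|\le3bn/d$. For a sparse labeling and a function $\psi:V\to L^{-1}\Z$, define
\begin{equation}\label{test}
m_u=\max_{v\in T(u)}\psi_v,\qquad \ell_{uv}=[-m_u-m_v]_{-2}^{L-1}\quad(uv\in E),
\end{equation}
with $\max\emptyset=-\infty$. Let $\mathcal C$ be the class of all functions $\ell$ obtained in this way. The next lemma is also proved in Appendix~\ref{app}.

\begin{lemma}\label{lemV}
$|\mathcal C|\le\exp(Cn\eta)$.
\end{lemma}

Let $\mathcal M$ be the set of matchings of $G$ that leave at most $k_0=C_1n\eta$ vertices uncovered, where the constant $C_1$ is fixed in Section~\ref{s521}. Call $M\in\mathcal M$ \emph{typical} if
\begin{equation}\label{typ}
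\ell(M)\ge\langle s,\ell\rangle-Ln/b\qquad\text{for all }\ell\in\mathcal C .
\end{equation}
The proof rests on two statements.

\begin{proposition}\label{prop2}
The typical matchings have total weight $\sum w(M)\ge\exp(-n/2-Cn\eta)$.
\end{proposition}

\begin{proposition}\label{prop3}
For every typical matching $M_0$, there is a perfect matching $M$ of $G$ with $|M\setminus M_0|\le Cnd^{-1/12}$.
\end{proposition}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm2}]
Let $\Delta_*=Cnd^{-1/12}$ be the bound in Proposition~\ref{prop3}, with $C\ge1$, and assign to each typical $M_0$ such a perfect matching $M$. By \ref{A3},
\[
w(M_0)\le d^{a\Delta_*}\,w(M)\,w(M_0\setminus M).
\]
For fixed $M$, there are at most $(en/(2\Delta_*))^{\Delta_*}\le d^{\Delta_*}$ choices of the set $F=M\setminus M_0$. Given $F$, the set $M_0\setminus M$ is a matching on the at most $2\Delta_*$ endpoints of $F$. By \ref{A1}, the total weight of all matchings on $j$ given vertices is at most $2^j$. Summing over $M_0$ and using Proposition~\ref{prop2}, we obtain
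\[
\exp(-n/2-Cn\eta)\le(4d^{a+1})^{\Delta_*}\haf S.\qedhere
\]
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop2} -- counting typical matchings}\label{s521}

\noindent\textbf{Step 1: near-perfect matchings.} The matrix $S$ is doubly stochastic. By the van der Waerden inequality (Egorychev, 1981; Falikman, 1981),
\[
\sum_\pi w(\pi)=\per S\ge n!/n^n\ge e^{-n}.
\]
By Lemma~\ref{lemC}, we can fix $C_1$ such that the permutations with at most $k_0/2$ cycles have total weight at least $e^{-n}/2$.

Take such a permutation $\pi$ with $w(\pi)>0$. In each cycle, delete the arc that leaves the smallest vertex. Along each remaining path, assign the edges alternately to two matchings $M_1$ and $M_2$. Each matching misses at most two vertices of each path, so $M_1,M_2\in\mathcal M$. Moreover, $w(\pi)\le w(M_1)w(M_2)$. The pair $(M_1,M_2)$ determines $\pi$ up to the orientation of the paths, hence up to $2^{k_0/2}$ choices. It follows that
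\begin{equation}\label{near}
\sum_{M\in\mathcal M}w(M)\ge\exp(-n/2-Cn\eta).
\end{equation}

\noindent\textbf{Step 2: deviations.} Fix $\ell\in\mathcal C$, and put $\rho=\ell/L$ and $\tau=1/b$. Then $|\rho_e|\le1$. The matrix $B=(s_{uv}e^{-\tau\rho_{uv}})$ has entries at most $3/d$. Since $e^{-x}\le1-x+x^2$ for $|x|\le1$, its row sums are at most
\[
r_u=\exp\Big(-\tau\sum_vs_{uv}\rho_{uv}+\tau^2\Big)\in[1/3,3].
\]
There are at most $(en/k_0)^{k_0}\le\exp(Cn\eta\log d)$ possible sets of uncovered vertices. For each of them, apply Lemma~\ref{lemB} to the principal submatrix of $B$ on the covered vertices. Reinserting the factors $r_u/e$ of the uncovered vertices costs at most $(3e)^{k_0}$. Hence
\[
\sum_{M\in\mathcal M}w(M)e^{-\tau\rho(M)}\le\exp\Big(-\frac n2-\tau\langle s,\rho\rangle+\frac{\tau^2n}2+Cn\eta\log d\Big).
\]
By Markov's inequality, the matchings with $\rho(M)<\langle s,\rho\rangle-\tau n$ have total weight at most
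\[
\exp\big(-n/2-\tau^2n/2+Cn\eta\log d\big).
\]
These are the matchings that violate \eqref{typ} for $\ell$. We have $\tau^2=d^{-1/3}$, which dominates $\eta\log d$, and $n>d$. By Lemma~\ref{lemV} and \eqref{near}, the matchings that are not typical therefore carry at most half of the weight of $\mathcal M$. \qed

\subsubsection{Proof of Proposition~\ref{prop3} -- completing a typical matching}

The next lemma shows that a typical matching controls all vertex potentials, including unbounded ones.

\begin{lemma}\label{lemP}
Let $M_0$ be typical, let $\psi:V\to\R$, and put $h_{uv}=\psi_u+\psi_v$. Suppose that $E_0\subset E$ satisfies $s(E_0)\le32nd^{-1/3}$ and that $h_e\le1$ for all $e\in E\setminus E_0$. Then
\[
\sum_{e\in E\setminus E_0}s_eh_e\le\sum_{e\in M_0}h_e^++Cnd^{-1/12}.
\]
\end{lemma}

\begin{proof}
Round $\psi$ down to $L^{-1}\Z$. This preserves the hypotheses, does not increase the right-hand side, and lowers the left-hand side by at most $n/L$. So we may assume that $\psi$ takes values in $L^{-1}\Z$. We may also assume that the left-hand side is nonnegative. As $s(E)=n/2$, the negative parts then satisfy
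\begin{equation}\label{neg}
\sum_{e\in E\setminus E_0}s_eh_e^-\le n/2 .
\end{equation}

\noindent\textbf{Step 1: choice of a labeling.} Choose the labels $\omega(v)$ independently and uniformly. By \ref{A3}, we have $1\le Nbs_{uv}\le N$ for $uv\in E$, and so
\[
p_{uv}:=\PR(v\in T(u))\in[bs_{uv}/2,\ bs_{uv}].
\]
Call a vertex $u$ \emph{spoiled} if $uv\in E_0$ for some $v\in T(u)$. The expected number of spoiled vertices is at most $2bs(E_0)$.

Fix $u$, and list its neighbors $v_1,v_2,\dots$ in order of decreasing $\psi$. If $\psi_{v_j}>m_u$, then none of $v_1,\dots,v_j$ lies in $T(u)$. Therefore
\[
\E\sum_vs_{uv}\mathbf 1\{\psi_v>m_u\}\le\frac2b\sum_jp_{uv_j}\prod_{i<j}(1-p_{uv_i})\le\frac2b .
\]
Call an edge $uv$ \emph{bad} if it lies in $E_0$, if it has a spoiled endpoint, or if $\psi_v>m_u$ or $\psi_u>m_v$. The set $E_1$ of bad edges satisfies
\[
\E\,s(E_1)\le(1+2b)s(E_0)+2n/b\le Cnd^{-1/6}.
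\]
Also $\E|T|\le bn/d$. By Markov's inequality, we can fix a sparse labeling with $s(E_1)\le Cnd^{-1/6}$.

\medskip
\noindent\textbf{Step 2: a bounded surrogate for $h$.} Let $\ell\in\mathcal C$ be given by \eqref{test}, and define
\[
t_u=\psi_u+m_u,\qquad t_u'=[t_u]_{-L}^1,\qquad q_{uv}=t_u'+t_v'+\ell_{uv}.
\]
Whenever $m_u$ and $m_v$ are finite, we have $h_{uv}=t_u+t_v+(-m_u-m_v)$. We claim that
\begin{align}
q_e&\le h_e^+ &&\text{for all }e\in E,\label{q1}\\
h_e&\le q_e+2h_e^-/(L-1) &&\text{for all }e\in E\setminus E_1.\label{q2}
\end{align}

To see \eqref{q1}, let $e=uv$. If $t_u<-L$ or $t_v<-L$, then $q_e\le-L+1+(L-1)=0$. If $-m_u-m_v<-2$, then $q_e\le1+1-2=0$. In all other cases, truncation increases none of the three summands, and $q_e\le h_e$.

To see \eqref{q2}, let $e=uv$ not be bad. Then $m_u\ge\psi_v$ and $m_v\ge\psi_u$ are finite. We have $t_u=h_{uv'}$ for some $v'\in T(u)$, and $u$ is not spoiled, so $t_u\le1$. Likewise $t_v\le1$. If $-m_u-m_v\le L-1$, truncation decreases none of the summands, and $h_e\le q_e$. Otherwise $h_e\le m_u+m_v<-(L-1)$, while $q_e\ge-2L+(L-1)=-L-1$. Then $h_e\le q_e+2\le q_e+2h_e^-/(L-1)$.

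\medskip
\noindent\textbf{Conclusion.} We have $q_e\ge-2L-2$ on $E$ and $h_e\le1$ on $E_1\setminus E_0$. Together with \eqref{q2} and \eqref{neg}, this gives
\[
\sum_{e\in E\setminus E_0}s_eh_e\le\langle s,q\rangle+\frac n{L-1}+(2L+3)s(E_1)\le\langle s,q\rangle+Cnd^{-1/12}.
\]
By \ref{A1}, the bound $t_u'\le1$, and \eqref{typ},
\[
\langle s,q\rangle=\sum_{u\in V}t_u'+\langle s,\ell\rangle\le q(M_0)+k_0+Ln/b .
\]
The assertion now follows from \eqref{q1}.
\end{proof}

Put $K=d^{1/3}$. Call a set $U\subset V$ \emph{small} if $|U|\le4K$. Call it \emph{thin} if it is not small and $\kappa(U)\le K$, and \emph{thick} otherwise. A family of sets is laminar if any two members are disjoint or nested. The following lemma, proved in Appendix~\ref{app}, is related to the structure of small cuts in simple graphs found by Kawarabayashi and Thorup (2019).

\begin{lemma}\label{lemL}
Let $\mathcal L$ be a laminar family of subsets of $V$. Let $E_0$ be the set of edges that lie inside a small member of $\mathcal L$ or belong to $\partial U$ for a thin member $U$. Then $s(E_0)\le32nd^{-1/3}$.
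\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop3}]
Let $\Delta$ be the minimum of $|M\setminus M_0|$ over all perfect matchings $M$ of $G$. We use Edmonds' duality theorem for minimum-cost perfect matchings (see Schrijver, 2003, Chapters 25 and 26), with cost $\mathbf 1\{e\notin M_0\}$. It provides real numbers $(\varphi_v)_{v\in V}$, a laminar family $\mathcal L$ of odd sets of size at least three, and numbers $y_U\ge0$ for $U\in\mathcal L$, such that
\[
\Delta=\sum_v\varphi_v+\sum_Uy_U,\qquad
\theta_e:=\varphi_u+\varphi_v+\sum_{U:\,e\in\partial U}y_U\le\mathbf 1\{e\notin M_0\}\quad(e=uv\in E).
\]
By \ref{A1},
\begin{equation}\label{dual}
\Delta=\langle s,\theta\rangle-\sum_Uy_U(\kappa(U)-1).
\end{equation}
By \ref{A2}, every term of the last sum is nonnegative. Since $\Delta\ge0$ and $\langle s,\theta\rangle\le n/2$, that sum is at most $n/2$. In particular,
\begin{equation}\label{thick}
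\sum_{U\text{ thick}}y_U\le\frac n{2(K-1)} .
\end{equation}
Put $Y=\sum_{U\text{ small}}y_U(|U|-1)$. By \ref{A1} and \ref{A3}, every set $U$ satisfies
\begin{equation}\label{iso}
\kappa(U)\ge|U|-|U|(|U|-1)/d .
\end{equation}
For small $U$, this gives $\kappa(U)-1\ge(|U|-1)(1-4K/d)$. Hence $Y\le n$, and
\begin{equation}\label{small}
\sum_{U\text{ small}}y_U(\kappa(U)-1)\ge Y-4Kn/d .
\end{equation}

We now absorb the small sets into the potentials. Let $\psi_v=\varphi_v+\sum_{U\text{ small},\,v\in U}y_U$ and $h_{uv}=\psi_u+\psi_v$. Then
\begin{equation}\label{theta}
\theta_e=h_e-2\sum_{U\text{ small},\ e\subset U}y_U+\sum_{U\text{ not small},\ e\in\partial U}y_U .
\end{equation}
On $M_0$ we have $\theta_e\le0$, and at most $(|U|-1)/2$ edges of $M_0$ lie inside an odd set $U$. Thus \eqref{theta} implies
\begin{equation}\label{Y}
\sum_{e\in M_0}h_e^+\le Y .
\end{equation}

Let $E_0$ be as in Lemma~\ref{lemL}. For $e\notin E_0$, only thick sets contribute to the sums in \eqref{theta}, so that $h_e\le\theta_e\le1$. On $E_0$ we use $\theta_e\le1$. This gives
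\[
\langle s,\theta\rangle\le s(E_0)+\sum_{e\in E\setminus E_0}s_eh_e+\sum_{U\text{ thick}}y_U\kappa(U).
\]
Insert this bound into \eqref{dual}, discard the terms of the thin sets, and apply \eqref{thick} and \eqref{small}. We obtain
\[
\Delta\le\sum_{e\in E\setminus E_0}s_eh_e-Y+Cnd^{-1/3}.
\]
By \eqref{Y} and Lemma~\ref{lemP}, the right-hand side is at most $Cnd^{-1/12}$.
\end{proof}

\appendix
\section{Auxiliary results}\label{app}

\begin{proof}[Proof of Lemma~\ref{lemB}]
Put $j_i=\lceil dr_i/3\rceil$. The $i$th row of $(d/3)B$ has entries in $[0,1]$ and sum at most $j_i$. It is therefore a convex combination of zero-one vectors with at most $j_i$ ones. Bregman's inequality (Bregman, 1973) bounds the permanent of a zero-one matrix with row sums at most $j_i$ by $\prod_i(j_i!)^{1/j_i}$. By multilinearity,
\[
\per B\le\prod_{i=1}^k\frac3d(j_i!)^{1/j_i}.
\]
The first assertion follows from $j!\le ej(j/e)^j$, from $d/9\le j_i\le d+1$, and from $3j_i/d\le r_i(1+9/d)$.

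For the second assertion, take a pair $(M,M')$ of perfect matchings. Orient each alternating cycle so that its smallest vertex is left along $M$, and regard common edges as transpositions. This is a weight-preserving injection from pairs into permutations.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemC}]
Let $\pi$ have $j$ cycles, and let $X$ be the set of their smallest vertices. Then $\pi$ is determined by its restriction $V\setminus X\to V\setminus\pi(X)$, because each of the resulting paths must be closed by one arc. The $j$ closing arcs have weight at most $d^{-j}$ altogether. Summing over the sets $X$ and $\pi(X)$ and applying Lemma~\ref{lemB} with $r_i=1$, we get
\[
\sum_\pi w(\pi)3^{\cyc(\pi)}\le\sum_{j=0}^n\binom nj^2\Big(\frac3d\Big)^je^{-(n-j)+Cn\eta}\le e^{-n+Cn\eta}\big(1+\sqrt{3e/d}\big)^{2n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemQ}]
In this proof all constants are absolute. A Gaussian polynomial $Z$ of degree at most two satisfies $\|Z\|_4\le3\|Z\|_2$ by hypercontractivity, and hence $\|Z\|_2\le9\|Z\|_1$ by H\"older's inequality. It also satisfies $\PR(|Z|\le t\|Z\|_2)\le C\sqrt t$ for $t>0$ if $Z\neq0$ (Carbery and Wright, 2001). Thus $1\le\|Q\|_2\le9$ and $\PR(Q\le t)\le C\sqrt t$, which gives $\E(\log Q)^2\le C$.

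Let $\sigma^2=\Var Q\le81$. Then $\PR(Q<1/2)\le16\,\E(Q-1)^4\le C\sigma^4$. Since $x-1-\log x\le2(x-1)^2$ for $x\ge1/2$,
\[
-\E\log Q=\E[Q-1-\log Q]\le2\sigma^2+\|\log Q\|_2\,\PR(Q<1/2)^{1/2}\le C\sigma^2 .
\]
Finally, Pinsker's inequality gives $\E[Q\log Q]\ge\frac12\|Q-1\|_1^2\ge\sigma^2/162$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemV}]
Put $J=3bn/d$. There are at most $(en/J)^JN^J$ choices of the set $T$ together with the labels on it. These data determine all sets $T(u)$. Fix them, and let $j=|T|\le J$. If $j=0$, there is only one function $\ell$, so assume $j\ge1$.

The function $\ell$ takes values in $L^{-1}\Z\cap[-2,L-1]$, a set with at most $3L^2$ elements. For $x>-2$ in this set, $\ell_{uv}\ge x$ holds if and only if
\[
\psi_{u'}+\psi_{v'}\le-x\qquad\text{for all }u'\in T(u),\ v'\in T(v).
\]
Such vertices $u',v'\in T$ are joined by a walk of length three. Hence $\ell$ is determined by the position of $\psi|_T\in\R^j$ relative to a fixed list of at most $3L^2d^{3a}j$ half-spaces.

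A list of $k\ge j$ half-spaces in $\R^j$ produces at most $\sum_{i\le j}\binom ki\le(ek/j)^j$ membership patterns. So there are at most $(3eL^2d^{3a})^j$ functions $\ell$ for the given data. Altogether, $\log|\mathcal C|\le CJ\log d\le Cn\eta$, because $J=3nd^{-5/6}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemL}]
The maximal small members of $\mathcal L$ are disjoint, and each vertex has at most $4K$ neighbors in its own member. So the edges inside small members have total $s$-measure at most $2Kn/d$.

By \eqref{iso}, we have $\kappa(U)\ge|U|/2$ whenever $|U|\le d/2$. Consequently,
\begin{equation}\label{gap}
\kappa(U)\le2K\quad\Longrightarrow\quad|U|\le4K\ \text{ or }\ |U|>d/2 .
\end{equation}
In particular, thin sets have more than $d/2$ elements. If $U'\subset U$ are both thin, then $\kappa(U\setminus U')\le2K$, so \eqref{gap} applies to their difference.

Arrange the thin members of $\mathcal L$ in a forest by inclusion. Call a member $U$ an \emph{anchor} if it is a leaf, if it has at least two children, or if it has a single child $U'$ with $|U\setminus U'|>d/2$. The leaves are disjoint, so there are at most $2n/d$ of them. The members with at least two children are no more numerous than the leaves. The differences $U\setminus U'$ of the third kind are also disjoint. Hence there are at most $6n/d$ anchors.

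Any other thin member has a single child, from which it differs in at most $4K$ vertices. It is therefore the top of a chain $U_0\subsetneq U_1\subsetneq\dots\subsetneq U_j$, in which $U_0$ is an anchor, each $U_i$ is the parent of $U_{i-1}$, and $|U_i\setminus U_{i-1}|\le4K$. Since $8K\le d/2$, induction and \eqref{gap} give $|U_i\setminus U_0|\le4K$ for all $i$. Thus $j\le4K$.

It follows that there are at most $(6n/d)(4K+1)\le30Kn/d$ thin members, each with $\kappa(U)\le K$. Therefore $s(E_0)\le32K^2n/d=32nd^{-1/3}$.
\end{proof}

\section*{References}
\small
\begin{description}[font=\normalfont,itemsep=0pt]
\item Alon, N. and Friedland, S. (2008). The maximum number of perfect matchings in graphs with a given degree sequence. \emph{Electron. J. Combin.} 15, N13.
\item Barvinok, A. (1999). Polynomial time algorithms to approximate permanents and mixed discriminants within a simply exponential factor. \emph{Random Structures Algorithms} 14, 29--61.
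\item Bregman, L. M. (1973). Some properties of nonnegative matrices and their permanents. \emph{Soviet Math. Dokl.} 14, 945--949.
\item Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.} 8, 233--248.
\item Costello, K. P. and Vu, V. (2009). Concentration of random determinants and permanent estimators. \emph{SIAM J. Discrete Math.} 23, 1356--1371.
\item Cuckler, B. and Kahn, J. (2009). Hamiltonian cycles in Dirac graphs. \emph{Combinatorica} 29, 299--326.
\item D\"ornemann, N. and Dette, H. (2024). Eigenvalue statistics for change-point detection in covariance matrices. arXiv:2409.15588.
\item Ebrahimnejad, F., Nagda, A. and Oveis Gharan, S. (2022). Counting and sampling perfect matchings in regular expanding non-bipartite graphs. \emph{Proc. ITCS 2022}.
\item Edmonds, J. (1965). Maximum matching and a polyhedron with 0,1-vertices. \emph{J. Res. Nat. Bur. Standards} 69B, 125--130.
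\item Egorychev, G. P. (1981). The solution of van der Waerden's problem for permanents. \emph{Adv. Math.} 42, 299--305.
\item Esperet, L., Kardo\v s, F., King, A. D., Kr\'al', D. and Norine, S. (2011). Exponentially many perfect matchings in cubic graphs. \emph{Adv. Math.} 227, 1646--1664.
\item Falikman, D. I. (1981). Proof of the van der Waerden conjecture on the permanent of a doubly stochastic matrix. \emph{Mat. Zametki} 29, 931--938.
\item Friedland, S., Rider, B. and Zeitouni, O. (2004). Concentration of permanent estimators for certain large matrices. \emph{Ann. Appl. Probab.} 14, 1559--1576.
\item Godsil, C. D. and Gutman, I. (1981). On the matching polynomial of a graph. In \emph{Algebraic Methods in Graph Theory}, 241--249. North-Holland.
\item Han, Y. and Song, Z. (2026). A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices. arXiv:2611.25547.
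\item Johansson, A., Kahn, J. and Vu, V. (2008). Factors in random graphs. \emph{Random Structures Algorithms} 33, 1--28.
\item Kawarabayashi, K. and Thorup, M. (2019). Deterministic edge connectivity in near-linear time. \emph{J. ACM} 66, Article 4.
\item Lov\'asz, L. and Plummer, M. D. (1986). \emph{Matching Theory}. North-Holland.
\item OpenAI (2026). Preprint on the perfect matching entropy conjecture of Anari, Oveis Gharan and Vinzant. Cited from memory.
\item Rudelson, M., Samorodnitsky, A. and Zeitouni, O. (2016). Hafnians, perfect matchings and Gaussian matrices. \emph{Ann. Probab.} 44, 2858--2888.
\item Rudelson, M. and Zeitouni, O. (2016). Singular values of Gaussian matrices and permanent estimators. \emph{Random Structures Algorithms} 48, 183--212.
\item Schrijver, A. (2003). \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer.
\item Soules, G. W. (2003). New permanental upper bounds for nonnegative matrices. \emph{Linear Multilinear Algebra} 51, 319--337.
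\end{description}

\end{document}
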